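\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\numberwithin{equation}{section}

\begin{document}

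\title[Hypergeometric functions of every rank and cusp forms]{Finite field hypergeometric functions of every rank associated to eigenvalues of cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McCarthy and Papanikolas related one value of a finite field ${}_4F_3$ to a Siegel eigenform, conditionally on a conjecture. We prove that for every $n$ the corresponding function ${}_nF_{n-1}(t)$ gives the Hecke eigenvalues of a cusp form on $\GL_n$ over $\Q$, for all nonzero rational $t$ outside an explicit set of $8n+2$ values, and we prove the analogue over totally real fields. For $n=4$ every rational $t\neq0,1$ gives a Siegel eigenform of degree $2$ and weight $3$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Many special values of hypergeometric functions over finite fields have been identified with Hecke eigenvalues of elliptic modular forms (see \cite{AO} and the survey \cite{DM}). McCarthy and Papanikolas \cite{MP} found a value that belongs to a Siegel modular form. In this paper we extend their result from one argument to all arguments, and, apart from an explicit finite set of arguments, from ${}_4F_3$ to every rank.

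Let $q$ be an odd prime power, let $\phi$ and $\varepsilon$ be the quadratic and trivial characters of $\mathbb{F}_q^*$, extended by zero, and let $g(\chi)$ be the Gauss sum. In the normalization of \cite{Mc,MP}, for $t\in\mathbb{F}_q^*$ put
\[
H_n(t)_q:={}_nF_{n-1}\biggl(\begin{array}{cccc}\phi,&\phi,&\dots,&\phi\\ &\varepsilon,&\dots,&\varepsilon\end{array}\Big|\;t\biggr)_q
=\frac{(-1)^{n-1}}{q-1}\sum_{\chi}\Bigl(\frac{g(\phi\chi)g(\overline\chi)\chi(-1)}{g(\phi)}\Bigr)^{n}\chi(t).
\]
The expression raised to the $n$th power is the Jacobi sum $\sum_u\phi(1-u)\overline\chi(u)$. Hence
\begin{equation}\label{for_sum}
H_n(t)_q=(-1)^{n-1}\sum_{u_1\cdots u_n=t}\ \prod_{i=1}^n\phi(1-u_i),\qquad H_n(1/t)_q=\phi((-1)^nt)\,H_n(t)_q .
\end{equation}
Ahlgren and Ono \cite{AO} evaluated $H_4(1)_p$. The result we start from concerns $t=-1$.

\begin{theorem}[McCarthy, Papanikolas \cite{MP}]\label{thm_MP}
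Let $a(p)$ and $b(p)$ be the coefficients of newforms $f_1\in S_2(\Gamma_0(32))$ and $f_2\in S_3(\Gamma_0(32),(\frac{-4}{\cdot}))$. Then $H_4(-1)_p=a(p)b(p)$ for odd primes $p$. If the conjecture of \cite[\S8.7]{vGvS} holds for the Siegel eigenform $F_7$ of degree $2$ and weight $3$, this number is $(\frac2p)$ times the eigenvalue of $T(p)$ on $F_7$.
\end{theorem}

For general $n$ and $t$, the numbers $H_n(t)_q$ are the Frobenius traces of a compatible system of Galois representations, to which the next theorem applies. We write $\omega$ for the cyclotomic character.

\begin{theorem}[{Patrikis, Taylor \cite[Thm.~A, Cor.~2.2]{PT}}]\label{thm_PT}
Let $K$ be totally real. Let $\{\rho_\ell\}$ be a weakly compatible system of semisimple representations of $G_K$, pure of weight $w$, with distinct Hodge--Tate weights, each preserving a nondegenerate $(-1)^w$-symmetric form up to $\omega^{-w}$. Then the system becomes automorphic over some finite extension of $K$. At every finite place its Frobenius-semisimple Weil--Deligne representation is independent of $\ell$ and pure of weight $w$.
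\end{theorem}

The extension is not known to be solvable, so this gives no eigenform over $K$. Our main result provides one.

\begin{theorem}\label{thm_main}
Let $n\geq2$, let $K$ be a totally real field, and let $t\in K^*$. Suppose that $4^nt$ and $4^n/t$ are not both algebraic integers. Then there is a cuspidal automorphic representation $\Pi$ of $\GL_n(\mathbb{A}_K)$ such that
\[
L\bigl(s-\tfrac{n-1}{2},\Pi_v\bigr)=\exp\Bigl(\sum_{r\geq1}H_n(t)_{q_v^r}\,\frac{q_v^{-rs}}{r}\Bigr)
\]
at every finite place $v$ where $2$, $t$ and $1-t$ are units.
\end{theorem}

For $K=\Q$ the hypothesis omits only $t=\pm2^k$ with $|k|\leq2n$. When $n=4$ we can treat these too, apart from the singular point $t=1$ settled in \cite{AO}. Odd $n$ gives Siegel eigenforms of every degree.

\begin{theorem}\label{thm_Siegel}
\textup{(1)} For every $t\in\Q\setminus\{0,1\}$ there is a cuspidal paramodular newform of degree $2$ and weight $3$ whose eigenvalues $\lambda_t(p)$, $\lambda_t(p^2)$ under $T(p)$, $T(p^2)$ satisfy
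\[
H_4(t)_p=\lambda_t(p),\qquad H_4(t)_{p^2}=2\lambda_t(p^2)-\lambda_t(p)^2+2p^2
\]
at every odd prime $p$ where $t$ and $1-t$ are units.

\textup{(2)} Let $n=2g+1$ and let $t\in\Q$ satisfy the hypothesis of Theorem \ref{thm_main}. Then, up to an at most quadratic twist, $L(s,\Pi)$ is the standard $L$-function of a cuspidal Siegel eigenform of degree $g$ and weight $g+1$ on a congruence subgroup.
\end{theorem}

The starting point is the congruence $\phi\equiv1\pmod2$, which makes the $2$-adic representation residually trivial. We prove the following case of the Fontaine--Mazur--Langlands conjecture. The \emph{Jordan type} of a representation at a finite place is that of the monodromy operator of its Weil--Deligne representation.

\begin{theorem}\label{thm_FM}
Let $K$ be a totally real or CM field and $c$ a complex conjugation. Let $\rho:G_K\to\GL_n(\overline\Q_2)$ be continuous, unramified almost everywhere, and de Rham with distinct Hodge--Tate weights at each embedding. Assume the following.
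\begin{enumerate}
\item The image of $\rho$ is a pro-$2$ group, and $\rho$ is strongly irreducible, that is, irreducible on every open subgroup.
\item There are $w\in\Z$ and a nondegenerate symmetric bilinear form such that $\langle\rho(g)x,\rho(cgc)y\rangle=\omega(g)^{-w}\langle x,y\rangle$.
\item At some finite place $v_0$ the Jordan type is $(m,\dots,m)$, where either $v_0\mid2$ or $n/m$ is a power of $2$.
\end{enumerate}
Then $\rho$ is attached to a regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_K)$.
\end{theorem}

Condition (3) holds if $n$ is a power of $2$, if $\rho$ is potentially crystalline at a place above $2$, or if $\rho$ has a single Jordan block somewhere.

The residually reducible lifting theorem of Allen, Newton and Thorne \cite{ANT} needs an ordinary representation, $p>3$, and distinct residual constituents. The theorems of Pan \cite{Pa}, Dotto and Thorne \cite{DT}, and the preprint \cite{OA} concern $n=2$. The method of Boxer, Calegari, Gee and Pilloni \cite{BCGP} for $\mathrm{GSp}_4$ imposes conditions at $2$ and $3$.

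We join $\rho$, after tensoring, to an automorphic representation by an irreducible family, and show that automorphy spreads along the family. Several ideas are borrowed. Taylor--Wiles primes for residually trivial representations come from Pan \cite{Pa} and Newton and Thorne \cite{NT1}, and spreading automorphy from a smooth point comes from \cite{NT2}. Arguments modulo a large fixed power of $p$ appear in work of Fakhruddin, Khare and Patrikis \cite{FKP} and of Thorne \cite{Th}. The tensor product trick is due to Harris \cite{Ha}, and our congruences extend a device of Skinner and Wiles \cite{SW}. Connectedness results for local deformation spaces in small weight are due to Kisin \cite{Ki2} and to Bartlett, Le Hung and Levin \cite{BLL}, by other methods.

Section \ref{sec_local} constructs local families, using the Fargues--Fontaine curve. Section \ref{sec_cong} produces an automorphic representation with prescribed Jordan types, and Section \ref{sec_lift} contains the lifting theorem. Section \ref{sec_hyp} treats the hypergeometric representations. Theorems \ref{thm_main}, \ref{thm_Siegel} and \ref{thm_FM} are proved in Section \ref{sec_proofs}, and Section \ref{sec_remarks} records what is left open.

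\section{Families of Local Galois Representations}\label{sec_local}

Throughout, $E$ is a finite extension of $\Q_2$, enlarged when convenient, with integers $\cO$ and uniformizer $\varpi$, and $\ord(2)=1$. In this section $K$ is a finite extension of $\Q_p$.

Call two representations $V_0,V_1$ of $G_K$ over $E$ \emph{linked} if, on some open subgroup, they are the fibers at two $E$-points of a continuous representation over a smooth connected affinoid algebra $A$. If $p=2$ we require all fibers to be semistable with the same Hodge--Tate weights. We may always \emph{shrink} $A$ so as to invert a function $h$ that is nonzero at both points. Indeed $\{h\neq0\}$ is connected \cite{Con} and is the increasing union of the affinoids $\{|h|\geq\delta\}$.

\begin{lemma}\label{lem_odd}
If $p\neq2$, two representations with the same Jordan type are linked.
\end{lemma}

\begin{proof}
Choose bases in which both have the same monodromy operator $N$. On a small open subgroup, inertia acts through $N$ and both representations are trivial modulo $4$. The relation $\Phi N=qN\Phi$ is linear in the Frobenius matrix $\Phi$, so $(1-T)\Phi_0+T\Phi_1$ defines a family over the closed unit disc.
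\end{proof}

\begin{prop}\label{prop_link}
Given $n$ and $b>0$ there is a constant $L$ with the following property. Let $p=2$, and let $V_0,V_1$ be de Rham of dimension $n$, with the same Hodge--Tate weights and Jordan type. Suppose that all their Frobenius slopes lie in an interval of length $b$, and that at each embedding of $K$ the extreme Hodge--Tate weights differ by at least $L$. Then $V_0$ and $V_1$ are linked.
\end{prop}

Let $C=\mathbb{C}_2\supset K$, assume that $E$ contains the Galois closure of $K$, and let $X_E$ be the Fargues--Fontaine curve of $C^\flat$ over $E$. Its points above $\infty$ correspond to the embeddings $x:E\to C$, and each gives an embedding $x^{-1}|_K$ of $K$. We divide degrees by $[E:\Q_2]$, and call a bundle with a single slope \emph{isoclinic}. We use these facts from \cite[Chs.~6, 8, 10]{FF}.

\begin{itemize}
\item[(F1)] $X_E$ is a Dedekind scheme whose closed points have untilts of $C^\flat$ as residue fields. Line bundles are classified by degree, and the trivial one has $H^0(\one)=E$ and $H^1(\one)=0$. After enlarging $E$, an isoclinic bundle is a sum of copies of one line bundle.
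\item[(F2)] A $(\varphi,N)$-module $D$ over $K$ with coefficients in $E$ gives a $G_K$-equivariant bundle with completion $B_{\rm dR}^+\otimes_{K_0}D$ above $\infty$. A filtration gives a modification there, by the lattice ${\rm Fil}^0$. The modification is isoclinic if the filtered module is slope-semistable. It is trivial exactly when the filtered module is admissible, and then its sections form the associated semistable representation.
\end{itemize}

Let $B$ be the Banach algebra of a closed annulus that is a fundamental domain for $\varphi$ and has $\infty$ in its interior. Let $\xi$ generate the ideal of $\infty$, and put $B_m=B/\xi^m=B^+_{\rm dR}/\xi^m$. A \emph{bundle over} an affinoid $E$-algebra $A$ is a finite projective $B\hot_{\Q_2}A$-module with a $\varphi$-semilinear identification of its restrictions to the two boundary circles. Its $H^0$ and $H^1$ are the kernel and cokernel of $\varphi-1$. Bundles over $E$ are the bundles on $X_E$, and their pullbacks to $A$ are called \emph{constant}. Since $\hot A$ is exact on Banach spaces, $H^0(\one_A)=A$ and $H^1(\one_A)=0$. In particular a successive extension of copies of $\one_A$ is trivial.

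Fix integers $0\leq\mu_{x,1}\leq\dots\leq\mu_{x,n}\leq m$ depending only on $x^{-1}|_K$. A \emph{frame} of a bundle $\cE$ of rank $n$ is a basis $e$ of $\cE/\xi^m$ over $B_m\hot A=\prod_xB_m\hot_{x,E}A$. Let $\cE(e)\subset\cE$ be the bundle obtained as the inverse image of the span of the $\xi^{\mu_{x,j}}e_{x,j}$. Call $e$ \emph{admissible} if $\cE(e)$ is trivial. Two admissible frames of a bundle on $X_E$ are \emph{joined} if they are connected by a chain of admissible frames over reduced connected affinoids.

\begin{lemma}\label{lem_open}
Every frame sufficiently close to an admissible frame is admissible.
\end{lemma}

\begin{proof}
Taking coordinates with respect to $e$ gives a map of Banach spaces
\[
{\rm ev}_e:H^0(\cE)\to\bigoplus_{x,j}B_{\mu_{x,j}}\hot_{x,E}A
\]
with kernel $H^0(\cE(e))$. If $e$ is admissible, this map is onto because $H^1(\cE(e))=0$, and its kernel has an $A$-basis $v_1,\dots,v_n$. By the open mapping theorem and successive approximation, for $e'$ near $e$ there are $v_j'\in\ker{\rm ev}_{e'}$ near $v_j$. Since $\det\cE(e')=\det\cE(e)$ inside $\det\cE$, we have $\bigwedge v_j'=a\bigwedge v_j$ with $a\in A$ near $1$. Thus $a$ is a unit and the $v_j'$ trivialize $\cE(e')$.
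\end{proof}

\begin{lemma}\label{lem_pencil}
There is a connected affinoid $U={\rm Sp}\,A$ in the closed unit disc, containing $0$ and $1$, with either of the following prescribed properties.
\begin{enumerate}
\item Given finitely many $T_j\neq0,1$ in residue fields $C_j$ of $X_E$, the function $T-T_j$ is a unit in $C_j\hot_EA$.
\item Given embeddings $f_0,f_1:\cF\to\cF'$ of bundles on $X_E$ with locally free cokernels, $(1-T)f_0+Tf_1$ is an embedding with projective cokernel over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The field $C_j$ has the same value group and residue field as its subfield $\overline E$. So there is $b_j\in\overline E$ with $|T_j-b_j|<r_j:=\min(|b_j|,|b_j-1|)$. Remove from the unit disc the open discs of radius $r_j$ about the conjugates of $b_j$.

(2) The locus $Z\subset X_E\times\mathbb{P}^1$ where the pencil drops rank is closed and misses $T=0,1$, so it is finite over $X_E$. On a one-dimensional component, the characteristic polynomial of $1/T$ has coefficients in $H^0(\one)=E$. Hence $Z$ is contained in the union of finitely many fibers over closed points of $\mathbb{P}^1_E$ and finitely many closed points. Remove small discs about the former and apply (1) to the latter. Then no prime of $B\hot A$ maps to $Z$.
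\end{proof}

By (1), two admissible frames with the same $\cE(e)$ are joined by linear interpolation.

\begin{lemma}\label{lem_isoclinic}
Any two admissible frames of an isoclinic bundle $\cE$ on $X_E$ are joined.
\end{lemma}

\begin{proof}
Let $e$ be admissible and choose a general $E$-basis $v_1,\dots,v_n$ of $H^0(\cE(e))$. By Gaussian elimination, the completion of $\cE$ at $x$ has a basis $\xi^{-\mu_{x,j}}u_xv_j$ with $u_x$ upper unitriangular. We may take this basis as $e$. The saturation $\cF_j\subset\cE$ of $\langle v_1,\dots,v_j\rangle$ is the modification of $\one^j$ given by the upper left $j\times j$ block of $u=(u_x)$.

We first make every $\cF_j$ isoclinic. As $\overline K$ is dense in $B_m$ \cite{Col}, we can approximate $u$ by a unitriangular $u'$ over $K'\otimes E$, where $n!$ divides $[K':K]$ and $E$ splits $K'$. The modification of $\one^j$ given by $u'$ comes from a filtration on the trivial $\varphi$-module, that is, from a weighted flag in $E^j$ for each embedding of $K'$. As $u'$ varies, these flags fill a dense open subset of the product of flag varieties. Slope-semistability is a Zariski open condition. It is nonempty, because distributing the $j$ cyclic orderings of a basis equally among the embeddings above each embedding of $K$ gives a sum of lines of equal slope. So by (F2) a general $u'$ makes all the modifications isoclinic.

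Write $\cE=\cL^{\oplus n}$. Apply Lemma \ref{lem_open} to $\xi^{-m}\one^n\otimes\cL^{-1}$ with exponents $m-\mu_{x,j}$. If $u'$ is close to $u$, it shows that the modification of $\one^n$ given by $(1-T)u+Tu'$ over the unit disc is isomorphic to the constant bundle $\cE$. We choose the isomorphism to be the identity at $T=0$. This joins $e$ to a frame for which all $\cF_j$ are isoclinic.

Now take two such frames $e^{(0)},e^{(1)}$. The degree of $\cF_j$ depends only on $\mu$, so by (F1) we can identify the two bundles $\cF_j$, taking the identity for $\cF_n=\cE$. Interpolate the two embeddings $\cF_j\to\cF_{j+1}$ for all $j$ by Lemma \ref{lem_pencil}(2). We obtain a full flag in $\cE_A$ with the constant graded pieces $\det\cF_j\otimes(\det\cF_{j-1})^{-1}$. Choose a frame $e'$ adapted to it. After rescaling its vectors, $e^{(i)}=e'(i)b_i$ with $b_i$ upper unitriangular. Put $e=e'((1-T)b_0+Tb_1)$. Then $\cE_A(e)$ is a successive extension of constant line bundles of degree zero, and so is trivial.
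\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_link}]
Extend $K$ so that $[K:\Q_2]$ is even and the $V_i$ are semistable and residually trivial. After a Tate twist, the lattices ${\rm Fil}^0$ are given by exponents $\mu_{x,j}\geq0$.

\emph{Step 1: chains suffice.} Consider the generic fiber of Kisin's ring of framed semistable deformations of the trivial residual representation with our weights. Its map to the stack of $(\varphi,N)$-modules is formally smooth \cite[\S\S3.2--3.3]{Ki1}. The locus in that stack with given Jordan type is smooth, since for fixed $N$ the possible $\varphi$ form a torsor under the centralizer of $N$. Hence the corresponding locally closed stratum $Z$ of the generic fiber is smooth.

Suppose that $V_0$ and $V_1$ are connected, on an open subgroup, by a chain of families over reduced connected affinoids whose fibers are semistable with our weights and Jordan type. On a smaller subgroup all these families are trivial modulo $2$, so they map to the stratum $Z$ for that subgroup. Thus $V_0,V_1$ lie in one connected component. Remove a hypersurface that contains the boundary of $Z$ and misses both points. What remains of the component is connected and an increasing union of affinoids, so $V_0$ and $V_1$ are linked.

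\emph{Step 2: reduction to frames.} Let $(m_1,\dots,m_k)$ be the Jordan type. For $a\in(A^*)^k$ let $D(a)$ be the sum of the $(\varphi,N)$-modules with one Jordan block on which $\varphi={\rm diag}(a_i,2a_i,\dots,2^{m_i-1}a_i)$. By smoothness we can move $V_i$ slightly so that $D_{\rm st}(V_i)=K_0\otimes D(a^{(i)})$, and no ratio of two diagonal entries of $\varphi$ is a root of unity. This module has finitely many subobjects over each extension of $K$.

The equivariant bundle $\cE_a$ of $D(a)$ is, as a bundle, a sum of line bundles $\cL(\alpha)$. Here $\alpha^{-1}$ runs over the diagonal entries, and the sections of $\cL(\alpha)$ satisfy $\varphi f=\alpha f$. Suppose that an admissible frame $e$ of $\cE_a$ is \emph{algebraic}, meaning that $e\in\GL_n(K'\otimes A)$ for a finite $K'/K$. Then $G_{K'}$ preserves $\cE_a(e)$ and acts continuously on $H^0(\cE_a(e))\cong A^n$. By (F2) this is a family as in Step 1.

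Given a chain of admissible pairs $(a,e)$ with algebraic ends, approximate first the frames at the junctions and then the families by algebraic ones, keeping the ends fixed. By Lemma \ref{lem_open} they remain admissible. So it is enough to find any chain of admissible pairs.

\emph{Step 3: for $a=a^{(i)}$, all admissible frames are joined.} By Lemma \ref{lem_open} we need only treat algebraic frames $e,e'$ whose flags are in general position with respect to all subobjects. Divide the embeddings of $K$ into two equal halves. A proper subobject of rank $r$ is modified by the $r$ largest exponents, whose mean exceeds the mean of all exponents by at least $L/n^2$. If $L>2n^2b$, it follows from (F2) that modifying at either half, or at both, gives an isoclinic bundle. In particular the frame $e''$ equal to $e$ on the first half and to $e'$ on the second is admissible.

Apply Lemma \ref{lem_isoclinic} to the bundle modified by $e$ on the first half, with the exponents set to zero there. It joins $e$ to $e''$. In the same way $e''$ is joined to $e'$.

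\emph{Step 4: moving $a$.} Put $a_i=a_i^{(0)}T_i^n/\prod_jT_j^{m_j}$ on the smallest polyannulus containing $(1,\dots,1)$ and a point with $T_i^n=a_i^{(1)}/a_i^{(0)}$. Then $\det\cE_a$ is constant, and all slopes stay within $3b$ of their mean $s$. At the second point $a=ua^{(1)}$ with $u$ a unit. This is an unramified twist, which on an open subgroup is connected to the trivial twist. By Step 3 it remains to find one admissible frame of $\cE_a$.

If $\ord\alpha>0$ everywhere and $y\in C^\flat$ has $0<|y|<1$, then
\[
f(y,\alpha)=\sum_{j\in\Z}[y^{2^j}]\alpha^{-j}
\]
is a section of $\cL(\alpha)$. At a Berkovich point we have $|[y]|=|y|^r$, with $r>0$ independent of $y$. The series has a unique largest term, and so is nonzero, unless $\ord\alpha\in2^{\Z}\,r\ord y$. If $\ord y'=\frac32\ord y$ and $\frac34<\ord\alpha/\ord\beta<\frac43$, then $f(y,\alpha)$ and $f(y',\beta)$ therefore have no common zero.

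Suppose that the slopes of two summands $\cL(\alpha),\cL(\beta)$ stay within $b'$ of $s$. Choose $h\in\Z$ with $7b'<h+s\leq7b'+1$. Applying the above to $2^h\alpha$ and $2^h\beta$ gives a constant subbundle $\cL(2^{-h})\subset\cL(\alpha)\oplus\cL(\beta)$, with quotient $\cL(2^h\alpha\beta)$. Repeating in the quotient of $\cE_a$, we get a full flag with constant graded pieces. Their slopes $s_j$ lie within a distance of $s$ that is bounded in terms of $n$ and $b$.

For $L$ large and each $x$, the vector $(s_j-s)_j$ is a rational convex combination of the permutations of $(\mu_{x,j}-\frac1n\sum_i\mu_{x,i})_j$. After enlarging $E$ we can therefore choose permutations $w_x$ such that $s_j$ is the average over $x$ of $\mu_{x,w_x(j)}$. Take a basis adapted to the flag and give its $j$th vector the exponent $\mu_{x,w_x(j)}$ at $x$. The resulting modification is a successive extension of copies of $\one_A$, and so is trivial.
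\end{proof}

\section{Congruences on Definite Unitary Groups}\label{sec_cong}

Let $F$ be a CM field containing $i$, with maximal totally real subfield $F^+$. Let $\chi_0:G_F\to\Z_2[i]^*$ be the character of the curve $y^2=x^3-x$. It has pro-$2$ image, is unramified outside $2$, and satisfies $\chi_0\chi_0^c=\omega$.

Call a representation $\rho$ of $G_F$ of dimension $d$ \emph{unitary} if it satisfies condition (2) of Theorem \ref{thm_FM} with $w=0$. Call it \emph{automorphic} if $\rho\otimes\chi_0^{1-d}$ is attached to a regular algebraic conjugate self-dual cuspidal representation. For representations that stay irreducible, automorphy is unaffected by algebraic twists and by solvable CM base change. It also passes from an irreducible representation induced from a cyclic CM extension to the inducing representation. See \cite[\S2.2]{BLGGT}.

Let $S$ be a finite set of finite places of $F^+$ containing those above $2$. Call $(F,S)$ \emph{adapted} if $F/F^+$ is unramified at all finite places and split at $S$, the degree $[F^+:\Q]$ is even, and $\chi_0$ is crystalline. We can achieve this by a solvable totally real base change, which may be prescribed at finitely many places and taken disjoint from a given number field \cite[Lem.~4.1.2]{CHT}.

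For even $d$ there is then a unitary group $G/F^+$ in $d$ variables that is compact at infinity and quasi-split at all finite places. At split places we identify it with $\GL_d$, and at inert places the level is always hyperspecial. We use the following facts \cite{La,BLGGT,BC,Ca1,Ca2}.

\begin{itemize}
\item[(U1)] An automorphic representation $\pi$ of $G$ has a base change to $\GL_d$, an isobaric sum of discrete representations agreeing with $\pi$ at split places. So if $\pi$ is generic at one split place, it is generic at all of them.
\item[(U2)] Attached to $\pi$, after twisting by $\chi_0^{d-1}$, is a semisimple $\rho_\pi$ with $\rho_\pi^c\cong\rho_\pi^\vee$. It is compatible with the local Langlands correspondence up to semisimplification, and is semistable at $v\mid2$ if $\pi_v$ has Iwahori fixed vectors. If the base change is cuspidal, then $\rho_\pi$ is unitary and the compatibility includes monodromy at all finite places.
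\item[(U3)] Every automorphic unitary representation of $G_F$ unramified outside $S$ is some $\rho_\pi$.
\end{itemize}

For a level $U$ and an $\cO[U]$-lattice $M$, let $\cS(U,M)$ be the module of algebraic modular forms, localized at the maximal ideal of the unramified Hecke algebra belonging to the trivial residual representation. It sees exactly those $\pi$ for which $\rho_\pi$ has pro-$2$ image. Before localization it is $\bigoplus_gM^{\Gamma_g}$, where $g$ runs over double coset representatives and $\Gamma_g=U\cap g^{-1}G(F^+)g$ is finite.

Let $k$ be the residue field at a split place $v$, and $k_j$ its extension of degree $j$. For a partition $\lambda$ of $d$ and a character $\theta$ of $\prod k_{\lambda_i}^*$, let $R_\lambda(\theta)$ be the Deligne--Lusztig virtual representation of $\GL_d(k)$, with the sign that makes its dimension positive \cite{DL}. Its reduction modulo $\varpi$ depends only on that of $\theta$. For an irreducible representation $\pi$ of $\GL_d(F_v)$, let $\pi^1$ be its invariants under the first principal congruence subgroup.

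\begin{lemma}\label{lem_types}
If $\pi^1$ has a constituent in common with the Gelfand--Graev representation, then $\pi$ is generic. For generic $\pi$ the following hold.
\begin{enumerate}
\item $\langle R_\lambda(1),\pi^1\rangle\geq0$. The inequality is strict if $\pi$ is an unramified twist of the Steinberg representation, or if $\pi$ is unramified and $\lambda=(1^d)$.
\item Let $\theta=\prod\theta_i\circ{\rm Norm}$, with distinct characters $\theta_i$ of $k^*$. If $\langle R_\lambda(\theta),\pi^1\rangle\neq0$, then $\pi$ is induced from $\bigotimes_i({\rm St}_{\lambda_i}\otimes\tilde\theta_i)$, where $\tilde\theta_i$ extends $\theta_i$.
\item Let $\theta=\theta_0\circ{\rm Norm}$, where $\theta_0$ is a character of $k_{d/m}^*$ with $d/m$ distinct conjugates. If $\langle R_{(d)}(\theta),\pi^1\rangle\neq0$, then $\pi$ is essentially square-integrable of Jordan type $(m,\dots,m)$.
\end{enumerate}
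\end{lemma}

\begin{proof}
The functor $\pi\mapsto\pi^1$ is exact and commutes with parabolic induction. It takes an essentially square-integrable representation of depth zero to the corresponding generalized Steinberg representation of the finite group \cite{SZ}. So the Gelfand--Graev multiplicity and the Whittaker dimension agree on standard modules of depth zero, hence on irreducible representations of depth zero.

A generic $\pi$ is induced from essentially square-integrable representations. If these are unramified twists of ${\rm St}_{\nu_j}$, the pairing in (1) is the number of fixed points of a permutation of cycle type $\lambda$ on $S_d/\prod S_{\nu_j}$. Otherwise it is zero. Parts (2) and (3) follow from the disjointness of Lusztig series, and from the orthogonality of the representations attached to an elliptic torus to all proper parabolic inductions.
\end{proof}

\begin{prop}\label{prop_aux}
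Let $\rho$ be a unitary representation of $G_F$ satisfying the hypotheses of Theorem \ref{thm_FM}. After a solvable CM base change, there are an even $\kappa>0$ and a strongly irreducible automorphic unitary $\sigma$ of dimension $2n$, with pro-$2$ image, such that
\begin{enumerate}
\item at each embedding the weights of $\sigma$ are the $h\pm\kappa$, where $h$ runs over the Hodge--Tate weights of $\rho$;
\item at each finite place $\sigma$ has the Jordan type of $\rho\oplus\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $d=2n$. Let $D>1$ be an odd integer divisible by every odd prime lying below $v_0$ or below a place where $\rho$ ramifies, and let $S$ consist of the places dividing $2D(D-1)$. The curve $Y:y^2=x(x-1)(x-D)$ has rational $2$-torsion, and has multiplicative reduction at the odd places of $S$. Its $(d-1)$st symmetric power is cuspidal automorphic \cite{NT2}. After base change we may assume that $(F,S)$ is adapted, that $\rho$ and $Y$ are semistable, that $\mu_{2^a}\subset F$ with $2^a>2d$, and that the residue fields above $2$ have more than $d+1$ elements. Let $\pi_Y$ be the representation of $G$ given by (U3).

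\emph{Choice of types.} For $v\in S\setminus\{v_0\}$ let $\tau_v=R_\lambda(\theta)$ be as in Lemma \ref{lem_types}(2), where $\lambda$ is the Jordan type of $\rho\oplus\rho$. Let $\tau_{v_0}$ be as in Lemma \ref{lem_types}(3). At odd places we take $\theta$ of $2$-power order. This is possible at $v_0$ because $d/m$ is then a power of $2$, and a faithful character of the Sylow $2$-subgroup of $k_{d/m}^*$ has distinct conjugates. Above $2$ we take $\theta$ trivial on the center. For this, give paired parts of $\lambda$ inverse characters, and at $v_0$ use a faithful character of $k_{d/m}^*/k^*$.

Choose a finite set $R$ of further split places whose Frobenius elements generate the Galois group of the maximal extension of $F$ of exponent $2$ unramified outside $S$. For $v\in R$ let $\tau_v=R_{(1^d)}(\theta)$, where the $\theta_i$ have $2$-power order and distinct squares.

Let $2^b$ bound the $2$-part of the order of any torsion element of $G(F^+)$, and choose one more split place $v_1$ with $q_{v_1}\equiv1\pmod{2^{a+b}}$. Let $U$ be hyperspecial away from $v_1$. At $v_1$ let it be the kernel of the map from the Iwahori subgroup to the maximal $2$-quotient of the diagonal torus over the residue field. The groups $\Gamma_g$ have odd order, so $\cS(U,-)$ is exact.

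\emph{Counting.} Put $\Gamma=\prod_{v\mid2}\GL_d(k_v)$. For a lattice $M$ with an action of $\prod_{v\mid2}U_v$, let $r(M)$ be the virtual rank of $\cS(U,M\otimes\bigotimes_{v\nmid2}\tau_v)$. By exactness there is a class function $\Phi$ on the elements of odd order in $\Gamma$ with
\[
r(M)=\sum_\gamma\Phi(\gamma)\,{\rm Br}_M(\gamma),
\]
where ${\rm Br}$ denotes the Brauer character. Also by exactness, $r$ is unchanged if every $\theta$ at an odd place is replaced by $1$.

Make this replacement, and let $M$ be the Gelfand--Graev representation of $\Gamma$, whose Brauer character is supported at $1$. By Lemma \ref{lem_types} and (U1), only generic $\pi$ contribute, each contribution is nonnegative, and that of $\pi_Y$ is positive. Hence $\Phi(1)>0$. Moreover $r(M)=0$ for any representation $M$ of $\Gamma$ with nontrivial central character, because $\det\rho_\pi$ has pro-$2$ image. So $\Phi$ is constant on the center $Z$ of $\Gamma$.

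Let $V_\kappa$ be the algebraic representation corresponding to the weights in (1). Its central character is that of a product of powers of $\det\rho$, $\chi_0$ and $\omega$. These are crystalline with pro-$2$ image, so it is trivial on $Z$. For $\gamma\notin Z$ we have ${\rm Br}_{V_\kappa}(\gamma)=o(\dim V_\kappa)$ as $\kappa\to\infty$, since the normalized irreducible characters of $SU(d)$ tend to zero off the center \cite{Ra}. With $\tau=\bigotimes_{v\mid2}\tau_v$ it follows that
\[
r(\tau\otimes V_\kappa)\sim|Z|\,\Phi(1)\dim\tau\,\dim V_\kappa .
\]
Fix a large even $\kappa$ for which this is nonzero.

\emph{Conclusion.} The rank $r(\tau\otimes V_\kappa)$ is a sum of ranks at Iwahori level at $v_1$, twisted by the torus characters $\theta$ of $2$-power order. One of these ranks is nonzero. Multiplying $\theta$ by a $2^b$th power does not change its restriction to any stabilizer $\Gamma_g$. So it does not change the reduction modulo $\varpi$ of the module of forms, as a Hecke module, and the rank is the same. We may thus assume that the components of $\theta$ have distinct squares.

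Let $\pi$ contribute to this rank. Then $\pi_{v_1}$ is an irreducible principal series, so $\pi$ is generic at all split places and Lemma \ref{lem_types} applies. Since $\pi_{v_0}$ is essentially square-integrable, the base change is cuspidal and $\sigma=\rho_\pi$ is irreducible. Properties (1) and (2) follow from (U2).

Suppose $\sigma$ is not strongly irreducible. Its weights are distinct, so by Clifford theory it is induced from a proper open subgroup of its image. That subgroup lies in one of index $2$, so $\sigma\cong\sigma\otimes\eta$ for a nontrivial quadratic $\eta$. At the places in $R\cup\{v_1\}$, $\sigma$ is a sum of characters with distinct squares, which forces $\eta$ to be trivial there. Thus $\eta$ is unramified outside $S$ and trivial at $R$, a contradiction.
\end{proof}

\section{Automorphy Lifting}\label{sec_lift}

\begin{theorem}\label{thm_lift}
Let $F\ni i$ be a CM field. Let $\rho_0,\rho_1$ be unitary representations of $G_F$ of even dimension $d$, with pro-$2$ images and unramified almost everywhere. Assume the following.
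\begin{enumerate}
\item[(a)] They are linked at every finite place.
\item[(b)] The elements of $G_{F(\mu_{2^\infty})}$ having distinct eigenvalues under both $\rho_0$ and $\rho_1$ span $M_d(E)$ under each of $\rho_0$ and $\rho_1$.
\item[(c)] Some $z\in G_F$ has $\rho_0(z)=\rho_1(z)=1$ and $\omega(z)\neq1$.
\end{enumerate}
If $\rho_0$ is automorphic, so is $\rho_1$.
\end{theorem}

Let $\cG=\GL_d\rtimes\{1,\jmath\}$, where $\jmath$ acts by inverse transpose. A unitary representation extends to a homomorphism $r:G_{F^+}\to\cG(E)$, which takes complex conjugations to elements $J\jmath$ with $J$ symmetric \cite[\S2.1]{CHT}.

\begin{lemma}\label{lem_lattice}
If $r$ has pro-$2$ image, it is conjugate to an integral homomorphism whose reduction is trivial on $G_F$ and takes $c$ to $J_0\jmath$. Here $J_0$ is the antidiagonal matrix of ones.
\end{lemma}

\begin{proof}
The midpoint of a stable lattice and its dual is a stable self-dual lattice over a ramified extension. The image of $r$ acts on the full flags of its reduction, with $c$ acting by orthogonal complement. The number of flags is odd, so one is fixed. In a basis $e_a$ adapted to it, $G_F$ is upper unitriangular modulo $\varpi$, and $\langle e_a,e_b\rangle\equiv0$ for $a+b\leq d$. Replace $e_a$ by $\beta^{2a-d-1}e_a$ with $\ord\beta>0$ small. Now $G_F$ is residually trivial and the form is residually antidiagonal. Rescale by units.
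\end{proof}

\begin{lemma}\label{lem_embed}
Let $\Delta'\to\Delta''$ be a surjection of pro-$2$ groups with finite kernel. Let $s'':G_{F^+}\to\Delta''$ be surjective and unramified outside $S\cup\infty$, with given local lifts to $\Delta'$ at $S\cup\infty$. Then, over a tower of quadratic extensions split at $S\cup\infty$, there is a surjective lift of $s''$ to $\Delta'$ that is unramified outside $S\cup\infty$ and locally conjugate to the given lifts.
\end{lemma}

\begin{proof}
By induction the kernel is central of order $2$. The obstruction lies in ${\rm Br}(F^+)[2]$ and vanishes at every place, so a lift exists. Twist it by a quadratic character so that it agrees with the given local lifts and ramifies somewhere outside $S$. It is then surjective. Take a quadratic extension split at $S\cup\infty$, ramified at every place outside $S$ where the lift ramifies, and ramified at one further place. This kills the extra ramification, which is tame of order $2$, and preserves surjectivity.
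\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lift}]
Take $E$ large enough to contain all eigenvalues of both representations, and normalize their extensions $r_0,r_1$ by Lemma \ref{lem_lattice}. Let $S$ contain the places above $2$, the ramified places, and at least one odd place.

\emph{Step 1: an approximate family.} Take the product of the closed unit disc and the affinoids given by (a) at the places of $S$. This gives a smooth connected $A$, with points $z_0,z_1$ and a function $T$ in the Noetherian ring $A^\circ$ of power-bounded elements, such that $T(z_i)=i$. Put $\fb=\ker(A^\circ\to\cO\times\cO)$ and
\[
\tilde r(g)=(1-T)r_0(g)+Tr_1(g)\in\cG(A^\circ).
\]
Interpolating changes of basis and shrinking $A$, we may assume that each local family $\rho_v$ specializes exactly to $r_0$ and $r_1$. Make a solvable base change preserving the image of $(r_0,r_1,\omega)$, so that $(F,S)$ is adapted and each $\rho_v$ is defined on the whole decomposition group $G_v$ and is trivial modulo $\varpi A^\circ$. At conjugate places we conjugate the families by elements $\tilde r(g)$.

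By (b), after shrinking $A$ there are finitely many $\gamma_j=\tilde r(g)$, with $g\in G_{F(\mu_{2^\infty})}$, that span $M_d(A)$ and have unit discriminants. Fix $\nu$ such that $\varpi^\nu$ is divisible in $A^\circ$ by $2$, by $\omega(z)-1$ and by these discriminants, and such that $\varpi^\nu M_d(A^\circ)\subset\sum A^\circ\gamma_j$. Put
\[
e=6\nu+1,\qquad m=12\nu+1 .
\]
Let $\Delta\subset\cG(A^\circ)\times\Z_2^*$ be the closed subgroup generated by the images of $(\tilde r,\omega)$ and the $(\rho_v,\omega)$. Modulo each $\varpi^k$ it is a finite $2$-group. Apply Lemma \ref{lem_embed} to its images in $\cG(A^\circ/\varpi^m\fb)\times\Z_2^*$ and $\cG(A^\circ/\fb)\times\Z_2^*$, using the involutions $\tilde r(c_v)$ at the real places. After a further base change, and conjugation of the $\rho_v$ by elements of $\Delta$, we obtain
\[
s:G_{F^+,S}\to\cG(A^\circ/\varpi^m\fb).
\]
It lifts $(r_0,r_1)$ and agrees with $\rho_v$ on $G_v$. The image of $(s,\omega)$ contains each $(\gamma_j,1)$ and $(1,\omega(z))$. The constant $\nu$ has not changed, and $F$ is fixed from now on.

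\emph{Step 2: auxiliary primes.} Let $W=M_d(\fb/\varpi^e\fb)$, a discrete module under $\Ad s$, and let $W^*={\rm Hom}(W,\mu_{2^\infty})$. Call $g\in G_{F(\mu_{2^\infty})}$ \emph{good} if $s(g)\equiv\gamma_j\pmod{\varpi^m}$ for some $j$. Suppose that a class $y\in H^1(G_{F^+,S},W^*)$ has $y(g)\in(g-1)W^*$ for all good $g$. We claim that $\varpi^{2\nu}y=0$.

Let $h$ lie in the kernel of $(s\bmod\varpi^m,\omega)$. For good $g$ the element $y(h)=y(hg)-y(g)$ annihilates $W^g\supset\fb\gamma_j$. So it annihilates $\varpi^\nu W$. Hence $\varpi^\nu y$ is inflated from the image of $(s\bmod\varpi^m,\omega)$. That image has a central element acting on $W^*$ by $\omega(z)$, so its cohomology is killed by $\varpi^\nu$. This proves the claim.

The Pontryagin dual of $H^1(G_{F^+,S},W^*)$ is a finitely generated $A^\circ$-module, so finitely many good elements $g_1,\dots,g_q$ suffice in the claim. Let $G_0$ be the maximal pro-$2$ quotient of $G_{F^+,S}$. All the cocycles factor through one finite quotient of $G_0$. By Chebotarev's theorem choose sets $Q_N=\{v_{1,N},\dots,v_{q,N}\}$ of places split in $F$, with Frobenius elements tending to $g_1,\dots,g_q$ in $G_0$ as $N\to\infty$. Their norms tend to $1$ in $\Z_2$. For large $N$, the classes in $H^1(G_{F^+,S},W^*)$ that vanish at $Q_N$ are killed by $\varpi^{2\nu}$.

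Put $S_N=S\cup Q_N\cup\infty$. Poitou--Tate duality, applied to the finite submodules of $W$ and passed to the limit, shows that $\varpi^{2\nu}$ kills both
\begin{equation}\label{for_PT}
\begin{gathered}
\ker\Bigl(H^2(G_{F^+,S_N},W)\to\bigoplus_{v\in S_N}H^2(G_v,W)\Bigr),\\
{\rm coker}\Bigl(H^1(G_{F^+,S_N},W)\to\bigoplus_{v\in S}H^1(G_v,W)\Bigr).
\end{gathered}
\end{equation}

Let $G_N$ be the maximal pro-$2$ quotient of $G_{F^+,S_N}$. We write all the $G_N$ as quotients $\fF/K_N$ of one finitely generated free pro-$2$ group. Its \emph{fixed} generators map to elements of $G_{F^+}$ independent of $N$, namely $c$ and lifts of generators of $G_0$ and of the maximal pro-$2$ quotients of the $G_v$, $v\in S$. Its other generators $\varphi_i,\tau_i$ map to a Frobenius element and a generator of inertia at $v_{i,N}$.

Pass to a subsequence so that $K_N$ converges to a closed normal subgroup $K_\infty$. This means that their images in any given finite quotient agree for large $N$. The maps $\fF\to G_N\to G_0$ converge to a surjection whose kernel is normally generated by $K_\infty$ and the $\tau_i$. Also $[\varphi_i,\tau_i]\in K_\infty$.

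\emph{Step 3: an exact family.} A \emph{solution of level $k$} is a homomorphism $s_k:\fF/K_\infty\to\cG(A^\circ/\varpi^k)$ that agrees with $s$ modulo $\varpi^e$, specializes to $r_0$ and $r_1$, and equals $\beta_v\rho_v\beta_v^{-1}$ at $v\in S$ for some $\beta_v\in1+\varpi M_d(\fb)$. Thus $s$ gives a solution of level $m$. All homomorphisms $\fF\to\cG(A^\circ/\varpi^k)$ with our residual representation factor through one finite quotient of $\fF$. So for large $N$, a solution is the same as a homomorphism $G_N\to\cG(A^\circ/\varpi^k\fb)$ with the corresponding properties.

Given $s_k$ with $k\geq m$, we construct a solution $s_{k+1}\equiv s_k\pmod{\varpi^{k-6\nu}}$. Take $N$ large. The obstruction $o$ to lifting $s_k$ modulo $\varpi^{k+e}\fb$ lies in $H^2(G_{F^+,S_N},W)$. It vanishes at $S$ and is killed by $2$ at the real places.

At $v_{i,N}$ choose lifts $\Phi,\Sigma$ over $A^\circ$ of the images of $\varphi_i,\tau_i$. As the norm is close to $1$, the tame relation is just commutation to our precision. Write $\Phi\Sigma\Phi^{-1}-\Sigma=\varpi^kY$ with $Y\in M_d(\fb)$. Since $\Sigma\equiv1\pmod{\varpi^e}$, the local obstruction is the class of $Y$ in $W/(\Ad\Phi-1)W$. The characteristic polynomial of $\Ad\Phi$ is $(X-1)^dP(X)$, where $P(\Ad\Phi)(\Ad\Phi-1)=0$ and $P(1)$ is a unit times the discriminant of $\Phi$. Thus $P(\Ad\Phi)Y=0$, and so $P(1)Y\in(\Ad\Phi-1)M_d(\fb)$. As $\Phi$ is congruent to some $\gamma_j$ modulo $\varpi^e$, the element $P(1)$ divides $\varpi^\nu$.

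So $\varpi^\nu o$ is locally trivial, and $\varpi^{3\nu}o=0$ by \eqref{for_PT}. This says that $s_k$ modulo $\varpi^{k-3\nu}\fb$ lifts modulo $\varpi^{k-3\nu+e}\fb$. At $v\in S$ the lift differs from $\beta_v\rho_v\beta_v^{-1}$ by a cocycle $y_v$ with values in $W$. Reduce modulo $\varpi^{k+1}\fb$, and identify $W$ with $M_d(\varpi^{k-6\nu}\fb/\varpi^{k+1}\fb)$. The discrepancies become $\varpi^{3\nu}y_v$, and by \eqref{for_PT} their classes come from a global class. Correcting the lift by a global cocycle, and changing the $\beta_v$ by multiples of $\varpi^{k-6\nu}$, gives $s_{k+1}$.

In the limit we obtain $s_\infty:\fF/K_\infty\to\cG(A^\circ)$. It specializes to $r_0$ and $r_1$, and is conjugate to $\rho_v$ at each $v\in S$.

\emph{Step 4: equations for the Hecke modules.} Let $U$ be Iwahori above $2$ and hyperspecial outside $S$. At the odd places of $S$ take it so small that all $\Gamma_g$ are trivial and $\rho_0$ occurs in $M_0=\cS(U,V)$, where $V$ is its weight. Define $M_N$ in the same way, with level at $v\in Q_N$ the kernel of the map from the Iwahori subgroup to the maximal $2$-quotient of $(k_v^*)^d$.

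We recall the standard properties of these modules \cite[\S\S3--4]{NT1}. The diamond operators $\delta_{i,a}$, for $1\leq a\leq d$, make $M_N$ finite free over a quotient $\Lambda/\mathfrak{a}_N$ of $\Lambda=\cO[[\delta_{i,a}-1]]$, and $\mathfrak{a}_N\to0$. The coinvariants are the forms of Iwahori level at $Q_N$. There are commuting Bernstein operators $u_{i,a}$, which we normalize so that on the $\pi$-isotypic part
\begin{equation}\label{for_Bern}
\tr\rho_\pi(\varphi_i^j\tau_i^l)=\sum_au_{i,a}^j\delta_{i,a}^l\qquad(j,l\geq0).
\end{equation}

Let $\fF^0\subset\fF$ be the subgroup of index $2$ corresponding to $F$. Let $\mathcal{P}$ be the universal deformation ring of its trivial $d$-dimensional determinant, which is Noetherian \cite{Ch}. Choose a surjection
\[
\cQ=\Lambda[[X_1,\dots,X_r]]\to\mathcal{P}\hot\Lambda[[u_{i,a}-1]].
\]
Then $\cQ$ acts on every $M_N$.

Let $A'$ be a connected component of the finite \'etale $A$-algebra that orders the eigenvalues of the $s_\infty(\varphi_i)$. It is a domain. The determinant of $s_\infty$ and the simultaneous eigenvalues of $s_\infty(\varphi_i)$ and $s_\infty(\tau_i)$ define $x:\cQ\to A'$. Points of $A'$ above $z_0$ and $z_1$ give $x_0,x_1:\cQ\to\cO$, which send each $\delta_{i,a}$ to $1$.

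Let $I$ be the ideal of those $f\in\ker x$ that are limits of elements $f_N$ annihilating $M_N$. For $v\mid2$ let $\fF_v\subset\fF^0$ be generated by the fixed generators at $v$. Fix an interval containing the Hodge--Tate weights of $\rho_0$, and let $\mathcal{I}_v\subset\cO[[\fF_v]]$ be the common annihilator of the semistable representations of $G_v$ with pro-$2$ image and weights in that interval. Then $I$ contains the kernel of the above surjection, the relations \eqref{for_Bern}, and the elements
\[
\tr(hg)-\tr(g),\quad\tr(cgc^{-1})-\tr(g^{-1}),\quad\tr(yg)\qquad(g\in\fF^0,\ h\in K_\infty,\ y\in\mathcal{I}_v).
\]

We claim that $\cQ/I$ has no nonzero tangent vector at $x_0$ relative to $\Lambda$. Since $\rho_0$ is absolutely irreducible, a tangent vector gives a representation $\rho'$ of $\fF^0$ over the dual numbers of $E$ \cite[Thm.~2.22]{Ch}. By nondegeneracy of the trace, $\rho'$ is trivial on $K_\infty$, conjugate self-dual, and killed by each $\mathcal{I}_v$. The matrix $\rho'(\tau_i)$ commutes with $\rho'(\varphi_i)$, which has distinct eigenvalues, so \eqref{for_Bern} gives $\rho'(\tau_i)=1$. Thus $\rho'$ is a representation of $G_{F,S}$.

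At $v\mid2$, every finite quotient of a lattice in $\rho'$ is a subquotient of a semistable lattice with bounded weights. By Liu's theorem \cite{Li}, $\rho'$ is semistable. It therefore gives a class in $H^1_g(F^+,{\rm ad}\,r_0)$, and this group equals $H^1_f$ because the local components are generic \cite[\S1]{NT1}. Newton and Thorne \cite[Thm.~A]{NT1} prove, for all primes, that $H^1_f$ vanishes for an automorphic unitary representation whose image on $G_{F(\mu_{p^\infty})}$ is enormous. This last condition is implied by (b). So $\rho'$ is constant, and so are the $u_{i,a}$, being simple roots. The claim follows.

Hence there are $f_1,\dots,f_r\in I$ whose Jacobian $J=\det(\partial f_j/\partial X_l)$ has $x_0(J)\neq0$. Choose $f_{j,N}\to f_j$ annihilating $M_N$, with Jacobian $J_N$, and put $P_N=\cQ/(\mathfrak{a}_N,f_{1,N},\dots,f_{r,N})$.

\emph{Step 5: from $x_0$ to $x_1$.} Write $f_{j,N}(X)-f_{j,N}(X')=\sum_lb_{jl}(X,X')(X_l-X'_l)$. The element $\det(b_{jl})$ acts on the finite free $P_N$-module $M_N\otimes_\Lambda P_N$, with $X$ acting on the first factor and $X'$ on the second. Its product with each $X_l-X_l'$ acts as zero. So
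\[
\alpha:M_N\to M_N\otimes_\Lambda P_N,\qquad w\mapsto\det(b_{jl})(w\otimes1)
\]
is $P_N$-linear. Its composite with the multiplication map to $M_N$ is $J_N$.

Every ordering of the Frobenius eigenvalues of $\rho_0$ occurs at Iwahori level. So there are surjections $M_N\to\cO$ on which $\cQ$ acts by characters $x_{0,N}\to x_0$. Take $w_N$ mapping to $1$. Then some coordinate of $\alpha(w_N)$, lifted to $h_N\in\cQ$, satisfies $\ord x_{0,N}(h_N)\leq\ord x_{0,N}(J_N)$. Along a subsequence $h_N\to h$ with $x_0(h)\neq0$. In particular $x(h)\neq0$.

Let $\mathfrak{n}\subset A'$ be the ideal of the point above $z_1$, and let $\mathfrak{p}=\ker x_1$. As $A'$ is a Noetherian domain, $x(h)\notin\mathfrak{n}^j$ for some $j$. The image $\mathcal{B}$ of $\cQ$ in $A'/\mathfrak{n}^j$ is finite free over $\cO$ and is killed by $\mathfrak{p}^j$. For each $k$ and large $N$, the map $\cQ\to\mathcal{B}/\varpi^k$ factors through $P_N$. Our coordinate then gives a $\cQ$-linear map $M_N\to\mathcal{B}/\varpi^k$ taking $w_N$ to $h$. If $\varpi^aM_N\subset\mathfrak{p}M_N$ for all large $N$, then $\varpi^{aj}h=0$ in $\mathcal{B}/\varpi^k$ for all $k$, which is false. Therefore
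\begin{equation}\label{for_unb}
\text{no fixed power of $\varpi$ kills $M_N/\mathfrak{p}M_N$ for all large $N$.}
\end{equation}

\emph{Step 6: removing $Q_N$.} The module $M_N/\mathfrak{p}M_N$ is a quotient of the forms of Iwahori level at $Q_N$. Modulo $q_v^{1/2}-1$, which tends to $0$, the Iwahori--Hecke algebra at $v\in Q_N$ is the group algebra of $\Z^d\rtimes S_d$. The element $\sum_{w\in S_d}w$ maps to hyperspecial level. Expand $\prod_{a<b}(u_a-u'_b)=\sum_lA_l(u)B_l(u')$. Then
\[
\sum_lA_l(u)\Bigl(\sum_ww\Bigr)B_l(u)=\sum_w\prod_{a<b}(u_a-u_{w(b)})\,w=\prod_{a<b}(u_a-u_b).
\]
Let $\mathcal{V}$ be the product of these Vandermonde elements over $Q_N$, so that $x_1(\mathcal{V})\neq0$. Modulo a power of $\varpi$ tending to infinity with $N$, the image of $M_0$ in $M_N/\mathfrak{p}M_N$ contains $x_1(\mathcal{V})(M_N/\mathfrak{p}M_N)$.

Suppose that $\rho_1$ is none of the finitely many $\rho_\pi$ occurring in $M_0$. Then some polynomial $\Theta$ in traces of words in the fixed generators kills $M_0$ and has $x_1(\Theta)\neq0$. By Nakayama's lemma $x_1(\Theta\mathcal{V})$ kills $M_N/\mathfrak{p}M_N$ for large $N$, contrary to \eqref{for_unb}. So $\rho_1=\rho_\pi$ for some $\pi$. Since $\rho_1$ is irreducible, the base change of $\pi$ is cuspidal. Solvable descent completes the proof.
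\end{proof}

\section{Hypergeometric Galois Representations}\label{sec_hyp}

Let $\cH_1$ be the quadratic Kummer sheaf of $1-u$ on $\mathbb{G}_m$, extended by zero, and let $\cH_n$ be its $n$-fold multiplicative convolution with compact supports. By Katz \cite[Thm.~8.4.2]{K1}, \cite[Ch.~8]{K2}, $\cH_n$ is lisse on $\mathbb{P}^1\setminus\{0,1,\infty\}$ over $\Z[1/2\ell]$. It has rank $n$, is geometrically irreducible and pure of weight $n-1$, and its monodromy at $0$ is a single unipotent Jordan block. By \eqref{for_sum} its Frobenius traces are the $H_n(t)_q$. For $K$ totally real and $t\in K\setminus\{0,1\}$, let $\rho_{t,\ell}$ be the semisimplified stalk at $t$.

\begin{prop}\label{prop_hyp}
\begin{enumerate}
\item The $\rho_{t,\ell}$ satisfy the hypotheses of Theorem \ref{thm_PT}, with $w=n-1$ and Hodge--Tate weights $0,1,\dots,n-1$.
\item The image of $\rho_{t,2}$ is a pro-$2$ group.
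\item If $|t|_v<|4|_v^n$ or $|1/t|_v<|4|_v^n$ at a finite place $v$, then $\rho_{t,2}$ has a single Jordan block at $v$, and is strongly irreducible.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The traces are real, so purity gives $\cH_n^\vee\cong\cH_n(n-1)$. The form is unique up to a scalar and is preserved by a regular unipotent element, so it is $(-1)^{n-1}$-symmetric. The stalk is the anti-invariant part of $H_c^{n-1}$ of the variety
\[
y^2=\prod(1-u_i)\neq0,\qquad\prod u_i=t.
\]
Being pure, it embeds in the cohomology of a smooth compactification. So it is de Rham, and crystalline at almost all places, with weights given by the Hodge filtration. The Betti realization is an effective polarizable variation of Hodge structure of weight $n-1$, with $N^{n-1}\neq0$ at $0$. By Schmid's limit mixed Hodge structure \cite{Sc}, all $n$ Hodge numbers are nonzero, and hence equal to $1$.

(2) Since $\phi\equiv1\pmod 2$, the reversed characteristic polynomial of Frobenius is congruent to the zeta function of $\{\prod u_i=t,\ u_i\neq1\}$ or to its inverse. By inclusion and exclusion, this variety is an integral combination of split tori, so its zeta function is a power of $1-X$ modulo $2$. Hence the residual semisimplification is trivial.

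(3) By \eqref{for_sum} we may assume $|t|_v<|4|_v^n$. Take $\ell$ odd and prime to $v$, and use \'etale cohomology of analytic spaces over $K_v$ \cite{Be}. We claim that $\cH_n$ has a nowhere vanishing section on the punctured disc $0<|t|<|4|^n$. For $n=1$ this holds because $\sqrt{1-t}$ converges there.

In general $\cH_n$ is the relative $H^1$ over $\mathbb{P}^1_x$ of $\cH_{n-1}(x)\otimes\cH_1(t/x)$, extended by zero at $x=0,\infty$. Cover $\mathbb{P}^1_x$ by the discs $|x|<|4|^{n-1}$ and $|t/x|<|4|$. By induction the sheaf has a nowhere vanishing section on their intersection, and the Mayer--Vietoris coboundary gives a section of $\cH_n$. On a geometric fiber, a section over either disc vanishes near its center $0$ or $\infty$. It therefore vanishes on the connected open subset where the sheaf is lisse, which contains the intersection. So the coboundary is injective on each fiber, and the claim follows.

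Thus $\rho_{t,\ell}$ has a Frobenius eigenvalue of weight $0$ at $v$. By Theorem \ref{thm_PT} its Weil--Deligne representation is pure of weight $n-1$, which forces $N^{n-1}\neq0$, and the same holds for $\ell=2$. A semisimple representation with a single Jordan block is irreducible on every open subgroup.
\end{proof}

\section{Proofs}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_FM}]
Pass to $F=K(i)$ and twist by $\chi_0^w$, so that $\rho$ is unitary. After a further base change take $\sigma$ and $\kappa$ as in Proposition \ref{prop_aux}.

Choose a totally real cyclic quartic extension of $F^+$ that is inert above $2$, and totally ramified at an odd place where $\rho$ and $\sigma$ are unramified. Let $M/F$ be its compositum with $F$, and let $M'/F$ be the quadratic subextension. Let $l$ be a large even integer. Choose algebraic characters $\psi$ of $G_M$ and $\psi'$ of $G_{M'}$, with pro-$2$ images and $\psi\psi^c=\psi'\psi'^c=1$, having these weights above each embedding in a CM type of $F$:
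\[
\psi':\ (-l,\,l),\qquad\psi:\ (-\kappa-l,\ \kappa-l,\ -\kappa+l,\ \kappa+l)\ \text{ in cyclic order}.
\]
To construct them, take $\vartheta/\vartheta^c$ for a character $\vartheta$ with half these weights, and remove the part of odd order. Put
\[
\rho_0=\sigma\otimes\Ind_{M'}^F\psi',\qquad\rho_1=\rho\otimes\Ind_M^F\psi .
\]
These are unitary of dimension $4n$, with pro-$2$ images. They have the same distinct Hodge--Tate weights and the same Jordan types. By base change and automorphic induction \cite{AC}, $\rho_0$ is automorphic. We check the hypotheses of Theorem \ref{thm_lift}.

(a) At odd places use Lemma \ref{lem_odd}. The places above $2$ are inert in $M$, so all Frobenius slopes of the induced factors equal their mean weight, which is $0$. The slopes of $\rho_0$ and $\rho_1$ are therefore bounded independently of $l$, and Proposition \ref{prop_link} applies for large $l$.

(b) Let $\Gamma$ be the open subgroup of $G_{F(\mu_{2^\infty})}$ that maps to the identity components of the algebraic monodromy groups of $\rho$ and $\sigma$. It surjects onto $\Gal(M/F)$, by the choice of the ramified place. Let $H$ be the Zariski closure of its image under $(\rho,\sigma,\Ind\psi,\Ind\psi')$, and let $H'$ be the derived group of $H^\circ$. Then $H'$ acts trivially on the induced factors. It acts irreducibly on $\rho$ and $\sigma$, and by Sen's theorem its weights there have multiplicity one.

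Let $\psi_0,\dots,\psi_3$ be the conjugates of $\psi$ in cyclic order. The characters $\psi_a/\psi_b$ for $a\neq b$, and $\psi_0\psi_2/\psi_1\psi_3$, have nonzero weights and are inverted by $c$. Since $c$ acts trivially on $\Gal(F(\mu_{2^\infty})/F)$, they have infinite order on $\Gamma$, and so are nonconstant on $H^\circ$. It follows that $\rho_1|_\Gamma$ is irreducible, and that every component of $H$ has an element with distinct eigenvalues on $\Ind\psi$. Its product with a general element of $H'$ has distinct eigenvalues on $\rho_1$. The same holds for $\rho_0$. So the elements of $\Gamma$ in (b) are Zariski dense in $H$, and they span by Burnside's theorem.

(c) Otherwise $\log\omega$ defines a nonzero character, fixed by $c$, of the Lie algebra of the image of $(\rho_0,\rho_1)$. This Lie algebra is reductive. Its center acts by scalars on each irreducible summand over $M$, and these summands are conjugate self-dual. So $c$ acts on the center by $-1$, a contradiction.

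Hence $\rho_1=\Ind_M^F(\rho\otimes\psi)$ is automorphic. So are $\rho|_{G_M}\otimes\psi$ and, by twisting and solvable descent, $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The hypothesis says that Proposition \ref{prop_hyp}(3) applies at some place. If $(\,,)$ is the $(-1)^{n-1}$-symmetric form on $\rho_{t,2}$, then $(x,\rho_{t,2}(c)y)$ is symmetric. So Theorem \ref{thm_FM} applies, with $m=n$. Local-global compatibility gives the Euler factors.
\end{proof}

\begin{lemma}\label{lem_four}
For $n=4$ and $K=\Q$, the conclusion of Theorem \ref{thm_main} holds for all $t\neq0,1$.
\end{lemma}

\begin{proof}
We may assume that $t=\pm2^k\neq1$ with $|k|\leq8$. Put $\rho=\rho_{t,2}\otimes\overline\Q_2$. In dimensions $2$ and $4$, condition (3) of Theorem \ref{thm_FM} is automatic.

Suppose first that $\rho$ is reducible. Purity of determinants shows that its constituents have weights $\{0,3\}$ and $\{1,2\}$. Each is then its own twisted dual, so the alternating form is nondegenerate on it and its determinant is $\omega^{-3}$. The second constituent is either strongly irreducible or induced from a character. In both cases it is a Tate twist of the representation of a newform of weight $2$, by Theorem \ref{thm_FM} or by automorphic induction. So at each good prime $p$ the polynomial
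\[
X^2-H_4(t)_pX+\tfrac12\bigl(H_4(t)_p^2-H_4(t)_{p^2}\bigr)-2p^3,
\]
whose roots are the traces on the two constituents, has a root divisible by $p$.

If $t\equiv1\pmod{15}$, then $t$ is $16^{\pm1}$ or $256^{\pm1}$. So, replacing $t$ by $1/t$ if necessary, $t$ falls in a row of the following table. The entries are computed from $H_4(t)_q=-\sum_{xy=t}H_2(x)_qH_2(y)_q$.
\begin{center}
\begin{tabular}{|c|c||r|r|l|}
\hline
$p$ & $t\bmod p$ & $H_4(t)_p$ & $H_4(t)_{p^2}$ & polynomial\\
\hline
$3$ & $-1$ & $0$ & $-12$ & $X^2-48$\\
$5$ & $-1$ & $-4$ & $276$ & $X^2+4X-380$\\
$5$ & $2$ & $12$ & $-236$ & $X^2-12X-60$\\
$7$ & $2$ & $-16$ & $-220$ & $X^2+16X-448$\\
\hline
\end{tabular}
\end{center}
Each polynomial is irreducible over $\Q$, and its constant term is not divisible by $p^2$. So no root is divisible by $p$, and $\rho$ is irreducible.

If $\rho$ is strongly irreducible, Theorem \ref{thm_FM} applies. Otherwise $\rho=\Ind_L^\Q V$, where $V$ is strongly irreducible and $L$ is a tower of quadratic extensions. By \cite{AC} it suffices to show that $V$ is automorphic. This is class field theory if $\dim V=1$. Let $\dim V=2$. The form on $V$ is nondegenerate or zero, and there are four cases.

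If $L$ is real and the form is nondegenerate, or if $L$ is imaginary and the form is zero, then $(x,\rho(c)y)$ is nondegenerate on $V$, and Theorem \ref{thm_FM} applies.

If $L$ is real and the form is zero, the conjugate of $V$ is $V^\vee\otimes\omega^{-3}$. By purity $\det V$ has Hodge--Tate weight $3$ at both embeddings. So $V$ and its conjugate have the same weights, which is impossible.

If $L$ is imaginary and the form is nondegenerate, $V$ has weights $\{0,3\}$ at one embedding and $\{1,2\}$ at the other. Its tensor induction to $G_\Q$ is then strongly irreducible and orthogonal with multiplier $\omega^{-6}$. It has weights $1,2,4,5$, and $c$ has trace $2$ on it. By Theorem \ref{thm_FM} it is attached to a regular algebraic cuspidal representation of $\GL_4(\mathbb{A}_\Q)$. But $c$ has trace $0$ on every such representation \cite{CL}. So this case does not occur either.
\end{proof}

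\begin{proof}[Proof of Theorem \ref{thm_Siegel}]
We use Arthur's classification \cite[\S\S1.4--1.5]{Ar}. A self-dual cuspidal representation of $\GL_n$ is orthogonal or symplectic, and its local parameters are of the same kind. Every member of the corresponding global packet occurs in the discrete spectrum of the quasi-split classical group.

(1) The representation $\Pi$ of Lemma \ref{lem_four} is self-dual with trivial central character. Its archimedean parameter is the sum of those of the discrete series of weights $2$ and $4$, which preserves no nondegenerate symmetric form. So $\Pi$ is symplectic and defines a packet for $\mathrm{PGSp}_4$. The member that is holomorphic at infinity and generic at all finite places contains a cuspidal paramodular newform of weight $3$, with spinor $L$-function $L(s-\frac32,\Pi)$ \cite{Sch}. At a good prime its Euler polynomial is
\[
1-\lambda_t(p)X+\bigl(\lambda_t(p)^2-\lambda_t(p^2)-p^2\bigr)X^2-\lambda_t(p)p^3X^3+p^6X^4 .
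\]
The first two power sums of the reciprocal roots give the stated identities.

(2) Twist $\Pi$ by its central character. As $n$ is odd, the result is orthogonal with trivial central character, and defines a packet for $\mathrm{Sp}_{2g}$. At infinity this is the discrete series packet with infinitesimal character $(g,\dots,1)$, which contains the holomorphic discrete series of scalar weight $g+1$. A discrete automorphic representation with this component is cuspidal, because the component is tempered \cite{Wa}. Its lowest weight vectors give the eigenform.
\end{proof}

\section{Closing Remarks}\label{sec_remarks}

At $t=-1$, Theorems \ref{thm_MP} and \ref{thm_Siegel} show that our newform has spinor $L$-function $L(s,f_1\otimes f_2)$ away from $2$. We have not compared it with the theta product $F_7$. The identity over $\mathbb{F}_{p^2}$ in Theorem \ref{thm_Siegel} has the form observed numerically for $F_7$ and $p<20$ in \cite[\S6]{MP}.

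One expects the hypergeometric $L$-function to be a product of cuspidal $L$-functions for every $n$ and every rational $t$. We have not proved this when $n\geq5$ and $t=\pm2^k$ with $|k|\leq2n$. For these values $\rho_{t,2}$ can be reducible or induced, and we have not shown that its strongly irreducible constituents satisfy the hypotheses of Theorem \ref{thm_FM}.

\end{document}
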